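# Extra-large type Artin groups are residually finite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Artin group whose labels are all at least 4 is residually finite and has separable parabolic subgroups. The same holds for every two-dimensional Artin group of hyperbolic type whose defining graph avoids an explicit list of 25 labelled triangles.

## 1. Introduction

Let $\Gamma$ be a finite simplicial graph with vertex set $S$, in which each edge $f$ has an integer label $m_f\ge2$. The Artin group $A_\Gamma$ is generated by $S$, with a relation $sts\cdots=tst\cdots$ for each edge $f=\{s,t\}$, both sides having $m_f$ letters. It has *large type* if all labels are at least 3, and *extra-large type* if all are at least 4. For $T\subseteq S$, the *standard parabolic subgroup* $A_T$ is the subgroup generated by $T$.

### Previous results

Whether all Artin groups are residually finite is a well-known open problem. The main known cases are:

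* spherical type, by linearity [CW, D];
* even groups of FC type [BMP], and even groups whose graph has no 4-clique [JS];
* three-generator groups, by work of Squier, Jankiewicz and Meyer [J1, J2, M], except those with labels $(2,3,m)$, $m\ge7$ odd;
* higher-rank families satisfying an orientation or partition condition on $\Gamma$ [J1, BJP];
* triangle-free graphs with no 4-cycle labelled entirely by 2, by Goldman [Go].

Goldman, and independently Mangioni and Sisto [MS], showed that Artin groups of large and hyperbolic type are residually hyperbolic. Mangioni and Sisto deduce residual finiteness on the assumption that certain hyperbolic groups are residually finite. They ask whether the conclusion holds unconditionally, and note that it is unknown even for generic Artin groups. Their assumption cannot be expected to follow from hyperbolicity alone, since a hyperbolic group that is not residually finite has been announced [O].

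### New results

Call $\Gamma$ **admissible** if no 4-cycle has all its labels equal to 2, and the labels $q\le r\le m$ of every triangle satisfy one of the following:

* $q\ge4$;
* $q=3$ and $m\ge6$;
* $q=2$, and either $r=3,\ m\ge14$, or $r\in\{4,5\},\ m\ge10$, or $r\ge6,\ m\ge8$.

Subgraphs of admissible graphs are admissible.

**Theorem A.** *If $\Gamma$ is admissible, then $A_\Gamma$ is residually finite and every standard parabolic subgroup is separable. In particular, every Artin group of extra-large type is residually finite.*

These groups are therefore Hopfian and sofic. Theorem A contains Goldman's theorem on Artin groups, and it settles the three-generator cases $(2,3,m)$ for odd $m\ge15$.

It also applies to random Artin groups in the model of [GV]. Choose the labels on $n$ generators independently and uniformly from $\{2,\dots,\lambda,\infty\}$, where $\infty$ means no edge. Admissibility fails with probability $O(n^3/\lambda^2+n^4/\lambda^4)$. So the group is residually finite with probability tending to 1 whenever $\lambda/n^{3/2}\to\infty$.

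We do not answer the question of Mangioni and Sisto in full. A two-dimensional graph of hyperbolic type is admissible unless it contains one of 25 triangles. Five of these have large type:
$$(3,3,4),\ (3,3,5),\ (3,4,4),\ (3,4,5),\ (3,5,5).$$
The others are $(2,3,m)$ with $7\le m\le13$; $(2,4,m)$ and $(2,5,m)$ with $5\le m\le9$; and $(2,6,6)$, $(2,6,7)$, $(2,7,7)$.

### Method

Kapovich and Schupp [KS], following Appel and Schupp [AS], take *all* relations of the two-generator subgroups as relators. Negative curvature relative to those subgroups then comes from one fact: such a relator has at least $2m$ syllables.

We replace the two-generator subgroups by finite quotients that keep this syllable bound and whose coset graphs have sparse cuts. The cuts give walls in the resulting hyperbolic quotient of $A_\Gamma$. We cut at only *one* edge $e$ of $\Gamma$ at a time, so that the spare curvature at the other edges makes the walls quasiconvex. The resulting cubical action need not be proper, but its stabilisers are controlled by $\Gamma-e$, which allows an induction.

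Passing to hyperbolic quotients is the strategy of [Go, MS]. We use the metric form of the syllable bound due to Charney and Davis [CD], and its hyperbolic version as in [CC]. Walls built from separated cutsets in links appear in Ashcroft [As]. The use of mod 2 homology covers to make walls separate goes back to Wise.

### Quoted results

"Virtually special" means virtually compact special. We use standard CAT(0) geometry [BH] and the following.

**(F1)** [AS; KS, §2] In the two-generator Artin group with label $m$, a nonempty cyclically reduced word representing 1 has at least $2m$ syllables.

**(F2)** [Sc] Finitely generated subgroups of finitely generated Fuchsian groups are separable.

**(F3)** [Sa, Theorem 3.1; see also HrW] A hyperbolic group acts cocompactly on the CAT(0) cube complex dual to finitely many orbits of walls associated with quasiconvex codimension-one subgroups.

**(F4)** [GM, Theorems A and D] Let a hyperbolic group $G$ act cocompactly on a CAT(0) cube complex. If hyperplane stabilisers are quasiconvex, so are cell stabilisers. If cell stabilisers are quasiconvex and virtually special, then $G$ is virtually special. (This builds on theorems of Agol and Wise.)

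**(F5)** [H, HaW] A quasiconvex subgroup of a virtually special hyperbolic group is virtually special and separable.

## 2. Finite quotients of two-generator Artin groups

Fix $m\ge2$. Let $D=\langle a,c\mid aca\cdots=cac\cdots\rangle$, and let $\Delta$ be the common value of the two words of length $m$. Conjugation by $\Delta$ fixes $a$ and $c$ if $m$ is even, and exchanges them if $m$ is odd.

For a quotient $Q$ of $D$, the *coset graph* $L(Q)$ has vertex set $Q/\langle a\rangle\sqcup Q/\langle c\rangle$. Each $g\in Q$ is an edge joining $g\langle a\rangle$ to $g\langle c\rangle$. A cycle of length $n$ gives a relation with $n$ nontrivial, cyclically alternating syllables. By (F1), $L(D)$ has girth at least $2m$.

Call $Q$ a **$p$-filling**, for $2\le p\le\infty$, if $a$ and $c$ have order $p$ in $Q$ and $L(Q)$ has girth at least $2m$. Thus $D$ is an $\infty$-filling.

For $m\ge4$ put $d=\lfloor m/2\rfloor$. A **cut system** for $Q$ is a $Q$-invariant partition of the half-edges of $L(Q)$ into sets, called *cuts*, such that:

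* **(C1)** distinct members of a cut lie on closed edges at distance at least $d-1$ from each other (in particular, on disjoint edges);
* **(C2)** every cycle contains an even number of members of each cut.

**Proposition 2.1.** *Let $V$ be a finite set of vertices of $L(D)$. For every sufficiently large even $p$ there is a finite $p$-filling $Q$ such that $L(D)\to L(Q)$ preserves distances between points of $V$. If $m\ge4$, then $Q$ can be chosen to have a cut system.*

### 2.1. An action on a tiling

Let $p\ge8$ be even and suppose $m\ge3$. Tile $\mathbb H^2$ by regular $m$-gons, with $p$ at each vertex, and let $P$ be the 1-skeleton. Fix an edge $\varepsilon$ with endpoints $y_a,y_c$. For $s\in\{a,c\}$, let $\rho(s)$ be the anticlockwise rotation through $2\pi/p$ about $y_s$.

Let $\sigma$ be the half-turn about the midpoint of $\varepsilon$. Then $\rho(c)=\sigma\rho(a)\sigma$, and $\rho(a)\sigma$ and $\rho(c)\sigma$ are rotations of order $m$ about centres of faces. Expanding their $m$th powers shows that both alternating products of length $m$ equal $\sigma^m$. So $\rho$ is a homomorphism from $D$ onto a Fuchsian group $F$, and $\rho(\Delta)$ preserves $\varepsilon$.

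The graph map $L(D)\to P$, $g\mapsto\rho(g)\varepsilon$, is locally surjective. Hence $F$ is transitive on the edges of $P$.

Define $\pi_p:D\to F\times\mathbb Z/p$ by $\rho$ and the total exponent sum. If $m=2$, let $\pi_p:\mathbb Z^2\to(\mathbb Z/p)^2$ be reduction modulo $p$.

**Lemma 2.2.** *Let $w=s_1^{k_1}\cdots s_n^{k_n}$, where the $s_i$ alternate between $a$ and $c$ and the $k_i$ are integers, possibly zero. Declare some exponents free and the others fixed, and let $\nu$ be the sum of the absolute values of the fixed ones. Suppose $p>\nu+mn$ and $\pi_p(w)=1$. Then the free exponents can be changed by multiples of $p$ so that $w=1$ in $D$.*

*Proof.* If $m=2$, treat each generator separately. If it has a free exponent, adjust that exponent. Otherwise its exponent sum is already zero, since $\nu<p$.

For $m\ge3$ we prove the following by induction on $n$.

$(*)$ *If $p>\nu+2n$ and $\rho(w)\varepsilon=\varepsilon$, then such changes can make $w=\Delta^r$ in $D$, with $|r|\le n$.*

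This suffices: the exponent sum $rm$ is divisible by $p>mn$, so $r=0$.

The case $n=0$ is trivial. Suppose some $k_i\equiv0\pmod p$. If $k_i$ is free, change it to zero; if it is fixed, it is already zero. Delete this syllable and merge its neighbours, if it has two. Declare the merged exponent free if either constituent was free. Then $n$ decreases and $\nu$ does not increase, so induction applies.

Now suppose no $k_i$ is divisible by $p$. Let $w_i$ be the prefix of $w$ with $i$ syllables, and put $\varepsilon_i=\rho(w_i)\varepsilon$ and $u_i=\rho(w_i)y_{s_i}$. The edge $\varepsilon_i$ is obtained by rotating $\varepsilon_{i-1}$ through $2\pi k_i/p$ about $u_i$. So $u_1,\dots,u_n$ is a non-backtracking path with both ends on $\varepsilon_0=\varepsilon_n$.

There is a subpath $u_i,\dots,u_j$ of at least three distinct vertices with $u_j$ adjacent to $u_i$. Indeed, if a vertex repeats, take a shortest closed subpath and omit its last edge. If none repeats, take the whole path; here $n\ge3$ because $\varepsilon_1\neq\varepsilon_0$.

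Adding the edge $u_ju_i$ gives a simple cycle with fewer than $p$ vertices. The disc it bounds has no interior vertex. For, as $p$ is even, the edges at such a vertex would extend to $p$ geodesic rays in $P$, meeting the cycle at distinct vertices.

The dual graph of the faces in the disc is therefore a tree. Root it at the face containing $u_ju_i$. Choose a leaf other than the root, or the root if it is the only face. This face has $m-1$ consecutive edges on the subpath. Hence $w$ has $m-2$ consecutive syllables, including neither the first nor the last, whose exponents are all congruent to one $\eta\in\{1,-1\}$. Change the free ones among them to $\eta$; the fixed ones already equal $\eta$.

Let $x^k$ and $y^l$ be the syllables on either side of this block. The block together with these two syllables equals $x^{k-\eta}\Delta^\eta y^{l-\eta}$. Moving $\Delta^\eta$ to the left gives $w=\Delta^\eta w'$, where $w'$ is alternating with $n-(m-2)$ syllables. The value of $\nu$ has increased by at most 2, and $\rho(w')$ preserves $\varepsilon$. Induction proves $(*)$. ∎

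### 2.2. Tracks

Assume $m\ge4$. The boundary of each face consists of $2m$ half-edges. A *track* is a class of the equivalence relation on half-edges of $P$ generated by being opposite in a face. The edges containing its members are its *rungs*.

Following a track in both directions gives a bi-infinite sequence of faces, consecutive ones sharing a rung. In each face, the two arcs between the rungs have lengths $d-1$ and $m-d-1$. Both are at least $d-1\ge1$.

Glue these faces abstractly along the rungs. The result is a complete hyperbolic strip whose boundary angles are at most $4\pi/p<\pi$. It therefore embeds in $\mathbb H^2$ as a closed convex set. In particular, a track contains only one half of each rung.

**Lemma 2.3.** *A non-backtracking edge path in $P$ with at least 2 and at most $d$ edges cannot have rungs of the same track as its first and last edges.*

*Proof.* Consider a disc made of faces that has at most $n$ corners with angle less than $\pi$. By Gauss–Bonnet its area is at most $n(\pi-2\pi/p)-2\pi$. One face has area $m(\pi-2\pi/p)-2\pi$, so $n\ge m$. In particular $P$ has girth $m$, and the given path is embedded.

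Suppose it has a subpath of length $\ell$ that meets the strip only at its endpoints. This subpath and an arc of the boundary of the strip bound a disc outside the strip. By convexity, only the $\ell+1$ vertices of the subpath can have angle less than $\pi$ in that disc. So $\ell\ge m-1>d$, which is impossible.

The path therefore lies in the strip. There, at least $d-1$ edges are needed to join distinct rungs, so the path has at least $d+1$ edges. ∎

**Lemma 2.4.** *There is a finite-index normal subgroup $J\lhd F$ such that a $p$-filling $Q$ has a cut system whenever $D\to F/J$ factors through $Q$.*

*Proof.* There are finitely many $F$-orbits of half-edges, and the tracks partition the half-edges. So there are finitely many orbits of tracks, and the stabiliser $F_\tau$ of a track $\tau$ acts cocompactly on its strip. In particular $F_\tau$ is finitely generated.

Call two tracks *close* if they have rungs within distance $m$ in $P$. The elements $g$ with $g\tau$ close to $\tau$ form finitely many double cosets $F_\tau g_iF_\tau$. By (F2) and Selberg's lemma, there is a torsion-free finite-index normal subgroup $J_0\lhd F$ with $g_i\notin F_\tau J_0$ whenever $g_i\notin F_\tau$. Choose one $J_0$ that works for representatives of all orbits of tracks. Then distinct tracks in one $J_0$-orbit are never close.

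Let $J=\ker\bigl(J_0\to H_1(J_0;\mathbb Z/2)\bigr)$. For $Q$ as in the statement there are coverings of graphs
$$L(Q)\longrightarrow J\backslash P\longrightarrow J_0\backslash P .$$
Define the cuts to be the full preimages in $L(Q)$ of the images of tracks in $J_0\backslash P$. They form a partition, which is $Q$-invariant because $J_0$ is normal.

No cut contains both halves of an edge. Any other failure of (C1) gives a non-backtracking path with between 2 and $d$ edges whose first and last edges carry members of one cut. Project it to $J_0\backslash P$ and lift it to $P$. Its first and last edges are then rungs of close tracks in one $J_0$-orbit, hence of the same track. This contradicts Lemma 2.3.

A $J_0$-orbit of tracks meets each face boundary in an even number of half-edges. It therefore defines a mod 2 cellular cocycle on the surface $J_0\backslash\mathbb H^2$, with edges subdivided. This cocycle becomes a coboundary on the mod 2 homology cover $J\backslash\mathbb H^2$, which proves (C2). ∎

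*Proof of Proposition 2.1.* Put $D_p=\pi_p(D)$. The generators have order $p$ in $D_p$. If $p>2m^2$, then Lemma 2.2 with all exponents free, together with (F1), shows that $L(D_p)$ has girth at least $2m$.

In a coset graph, $g\langle s\rangle$ and $h\langle t\rangle$ are joined by a path of length $\ell$ exactly when $g^{-1}h$ lies in an alternating product $\langle s\rangle\cdots\langle t\rangle$ with $\ell+1$ factors. Apply Lemma 2.2 to a fixed word for $h^{-1}g$ followed by $\ell+1$ free syllables, inserting a zero syllable if needed. For large $p$ it shows that if such a path exists in $L(D_p)$, then one exists in $L(D)$. Only finitely many pairs of vertices and lengths $\ell$ are relevant. So distances on $V$ are preserved in $L(D_p)$ for large $p$.

The group $D_p$ is residually finite, and for each $R$ it has only finitely many elements that are products of at most $R$ syllables. Choose a finite quotient $Q$ of $D_p$ that is injective on this set. For large $R$, the girth bound and the distances on $V$ persist in $L(Q)$. If $m\ge4$, we may also require $D_p\to F/J$ to factor through $Q$, and apply Lemma 2.4. ∎

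## 3. The quotient groups and their complexes

Let $\Gamma$ be admissible. Fix $p$, and for each edge $f$ fix a $p$-filling $Q_f$ of the corresponding two-generator Artin group. Define
$$G=G_\Gamma=\langle S\mid s^p=1\ (s\in S),\ \text{all relations of every }Q_f\rangle,$$
omitting the power relations if $p=\infty$. The group $A_\Gamma$ itself has this form. Subgraphs of $\Gamma$ always carry the same fillings. For $T\subseteq S$, write $\Gamma_T$ for the induced subgraph and $G_T$ for its group.

**Theorem B.** *Suppose that $p$ and all the $Q_f$ are finite, and that $Q_f$ has a cut system whenever $m_f\ge4$. Then $G$ is hyperbolic and virtually special.*

### 3.1. The complex

Choose angles $\alpha_f$ such that
$$\pi/m_f\le\alpha_f\le\pi/2,\qquad \alpha_f+\alpha_{f'}+\alpha_{f''}\le\pi\ \text{ for each triangle } f,f',f''\text{ of }\Gamma. \tag{1}$$
The *standard angles* $\alpha_f=\pi/m_f$ satisfy (1).

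The *chamber* $K$ has a vertex $o$ and a unit segment $[o,v_s]$ for each $s\in S$. For each edge $f=\{s,t\}$, attach a symmetric Euclidean kite with vertices $o,v_s,v_f,v_t$ and respective angles $\pi-\alpha_f,\ \pi/2,\ \alpha_f,\ \pi/2$. The *$s$-mirror* is $\{v_s\}\cup\bigcup_{f\ni s}[v_s,v_f]$. Write $K_T\subseteq K$ for the chamber of $\Gamma_T$.

Let $X=X_\Gamma$ be the quotient of $G\times K$ by the identifications $(g,x)\sim(gs,x)$ for $x$ in the $s$-mirror. Translates of $v_f$ are called *$f$-vertices*, and translates of its kite are *$f$-kites*.

This is the development of the simple complex of groups on $K$ with local groups $1$, $\langle s\rangle$ and $Q_f$. Its local developments have the following links:

* at $o$, the graph $\Gamma$, with edge lengths $\pi-\alpha_f$;
* at $v_s$, the complete bipartite graph on $\langle s\rangle$ and $\{f:f\ni s\}$, with edge lengths $\pi/2$;
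* at $v_f$, the graph $L(Q_f)$, with edge lengths $\alpha_f$.

By (1) and the girth bound, every cycle in these links has length at least $2\pi$. By [BH, II.12.28], the local groups embed in $G$ and $X$ is CAT(0), with these links. We identify $g\in G$ with the point $go$.

### 3.2. Convexity

Call a subgraph of a link *$\pi$-convex* if every nontrivial non-backtracking path that meets it exactly at its endpoints has length at least $\pi$. We use the following standard criterion.

> Let $N$ be a connected complex mapping to $X$ isometrically on cells, where kites may be subdivided along the diagonals $[o,v_f]$. If each vertex link of $N$ embeds with $\pi$-convex image, then $N$ embeds as a convex subspace of $X$.

Indeed, the map is locally an isometric embedding, and [BH, II.4.14] applies. Note that if all edges of a link have length at least $\pi/2$, then every induced subgraph is $\pi$-convex.

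**Lemma 3.1.** *The map $G_T\to G$ is injective, and $G_TK_T$ is convex in $X$. If $p$ and all the $Q_f$ are finite, then $G$ is hyperbolic and $G_T$ is quasiconvex.*

*Proof.* Apply the criterion to $X_{\Gamma_T}\to X$. The links at $o$ and $v_s$ embed as induced subgraphs, and the links at $v_f$ map isomorphically. This proves the first sentence.

In the finite case, $G$ acts properly and cocompactly on $X$. Replace each kite by a hyperbolic kite with sides $[o,v_s]$, $[o,v_t]$ of length $\delta$, right angles at $v_s,v_t$, and angle $\pi/m_f$ at $v_f$. As $\delta\to0$, its angle at $o$ tends to $\pi-\pi/m_f$. By admissibility, these limits sum to more than $2\pi$ around every cycle of $\Gamma$. So for small $\delta$ the new metric is CAT($-1$), and $G$ is hyperbolic. Finally, $G_T$ acts cocompactly on a convex subspace of the Euclidean complex, so it is undistorted and hence quasiconvex. ∎

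From now on we use only the Euclidean metrics.

## 4. Walls

In this section, assume the hypotheses of Theorem B, and assume that $\Gamma$ is complete with at least three vertices. Let $e=\{a,c\}$ be an edge with the largest label $m$; then $m\ge4$. Put $d=\lfloor m/2\rfloor$ and $T=S\setminus\{a,c\}$.

Use the standard angles for all $f\ne e$. Put $M_0=K_T\cup[o,v_e]$, where $[o,v_e]$ is the diagonal of the $e$-kite. There are two cases.

* **Thin case, $m\le7$.** Put $\alpha_e=\pi/d$ and $M=M_0$.
* **Thick case, $m\ge8$.** Put $\alpha_e=\pi/(d-1)$ and $M=K$.

We check (1). Every edge lies in a triangle. So by admissibility, all labels are at least 4 if $m\le5$, and at least 3 if $m\le7$. In the thin case this gives
$$\alpha_e+2\alpha_f\le\pi\qquad(f\ne e), \tag{2}$$
which implies (1). In the thick case, the admissibility conditions give $1/q+1/r+1/(d-1)\le1$ for each triangle $(q,r,m)$ containing $e$, so (1) holds again.

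### 4.1. Carriers

A *flag* is a pair $(g,s)\in G\times\{a,c\}$. In the link of $gv_e$, the chamber $gK$ contributes an edge. Identify $(g,s)$ with the half of that edge adjacent to $g\langle s\rangle$. The invariant cut system of $Q_e$ then partitions the flags at each $e$-vertex into cuts.

Consider the $G$-invariant equivalence relation on flags generated by the rules:

1. $(g,s)\sim(gt,s)$ for $t\in T$;
2. flags in the same cut are equivalent.

For an equivalence class $\Omega$, define its *carrier* to be
$$N_\Omega=\bigcup_{(g,s)\in\Omega}gM .$$

**Lemma 4.1.** *The carrier $N_\Omega$ is convex. Each $g\in G$ occurs in at most one flag of $\Omega$. The flags of $\Omega$ at any $e$-vertex of $N_\Omega$ form a single cut.*

*Proof.* Take a separate copy of $M$ for each flag in $\Omega$. Glue the copies for $(g,s)$ and $(gt,s)$ along the part of the $t$-mirror lying in $M$. Identify the vertices $v_e$ of copies whose flags lie in the same cut. The result is a connected complex $N$ mapping onto $N_\Omega$. All three assertions follow once $N$ embeds convexly.

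By construction, each vertex link of $N$ maps injectively. We check that the images are $\pi$-convex.

*At $v_f$ with $f\subseteq T$.* The image is the whole link.

*At $v_t$ with $t\in T$.* The image is an induced subgraph of the complete bipartite link.

*Thin case, at $o$.* The image is $\Gamma_T$ together with the midpoint of $e$. A path leaving $\Gamma_T$ and returning to it has at least two edges. A path from the midpoint to $\Gamma_T$ has length at least $(\pi-\alpha_e)/2+(\pi-\alpha_f)$ for some $f\neq e$, which is at least $\pi$ by (2). A loop has length at least $2\pi$.

*Thin case, at $v_e$.* The image consists of the midpoints of the edges carrying one cut. By (C1), they are at distance at least $d\alpha_e=\pi$ from each other.

*Thick case, at $o$.* The image is the whole link.

*Thick case, at $v_a$ and $v_c$.* The image is the star of one vertex of the complete bipartite link, which is an induced subgraph.

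*Thick case, at $v_f$ with $f=\{s,t\}$, $s\in e$, $t\in T$.* The image is the star of a coset of $\langle t\rangle$, of diameter $2\alpha_f$. A path leaving and returning has length at least $2\pi-2\alpha_f\ge\pi$.

*Thick case, at $v_e$.* The image consists of the closed edges carrying one cut. By (C1), they are at distance at least $(d-1)\alpha_e=\pi$ from each other. A path leaving one of them and returning to it has length at least $2\pi-\alpha_e$.

The convexity criterion now applies. ∎

There are two $G$-orbits of flags, and the classes partition the flags. So there are finitely many orbits of classes, and $\operatorname{Stab}(\Omega)$ has finitely many orbits on $\Omega$. It acts cocompactly on the convex set $N_\Omega$, and is therefore quasiconvex.

### 4.2. Separation

Let $\Theta\subset X$ be the connected graph formed by all the segments $g[o,v_s]$, $s\in S$. Its vertices are the elements $g$ and the cosets $g\langle s\rangle$. Regard the flag $(g,s)$ also as the edge of $\Theta$ from $g$ to $g\langle s\rangle$. Given $\Omega$, call $g$ *marked* if it occurs in a flag of $\Omega$.

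**Lemma 4.2.** *There is a colouring $\chi$ of the vertices of $\Theta$ by $\mathbb Z/2$ that changes exactly across the edges in $\Omega$. There is also a locally constant function $X\setminus N_\Omega\to\mathbb Z/2$ that equals $\chi(g)$ on $gK\setminus N_\Omega$ for every unmarked $g$.*

*Proof.* The simply connected space $X$ is obtained from $\Theta$ by coning off one subdivided copy of $L(Q_f)$ for each $f$-vertex. So $\chi$ exists provided that every cycle in such a copy meets $\Omega$ an even number of times.

If $f=e$, this is (C2). If $f\subseteq T$, the copy contains no flag. Otherwise $f=\{s,t\}$ with $s\in e$ and $t\in T$. The elements $g$ of the copy with $(g,s)\in\Omega$ then form a union $U$ of cosets of $\langle t\rangle$. The edges of $\Omega$ in the copy are exactly those leaving the vertex set $U\cup\{g\langle t\rangle:g\in U\}$, so the parity is even.

For the second assertion, put $W=\bigcup_{g\text{ marked}}gM_0$, a closed subset of $N_\Omega$. We first colour $X\setminus W$ away from the $f$-vertices. If $g$ is unmarked, give $gK$ the colour $\chi(g)$, which equals $\chi(g\langle s\rangle)$ for all $s$. If $g$ is marked, then $g(K\setminus M_0)$ has two components, containing $gv_a$ and $gv_c$. Give them the colours $\chi(g\langle a\rangle)$ and $\chi(g\langle c\rangle)$ respectively.

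Away from the $f$-vertices, distinct chambers $gK$ and $hK$ meet only along an $s$-mirror, with $h\in g\langle s\rangle$. If $s\in e$, both chambers give that mirror the colour $\chi(g\langle s\rangle)$. If $s\in T$, then $\chi(g)=\chi(h)$, and for $u\in e$ we have $(g,u)\in\Omega$ exactly when $(h,u)\in\Omega$. The two chambers are then coloured identically.

So the colouring is well defined and locally constant. It extends over the $f$-vertices outside $W$ because their links are connected. ∎

The two colours define the two *sides* of $\Omega$, both among the vertices of $\Theta$ and in $X\setminus N_\Omega$.

**Lemma 4.3.** *Let $Y\subseteq X$ be a union of kites such that every edge of $Y$ lies in at least two kites of $Y$. If $Y$ contains the $e$-kite of $gK$, and $\Omega$ is the class of a flag $(g,s)$, then $Y$ has points arbitrarily far from $N_\Omega$ on both sides of $\Omega$.*

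*Proof.* Every nontrivial geodesic segment of $X$ contained in $Y$ extends to a geodesic ray of $X$ contained in $Y$. Indeed, the link in $Y$ of any point has no vertex of valence less than 2. From any direction, we can therefore follow a non-backtracking path of length $\pi$ in that link. Links in $X$ have girth at least $2\pi$, so the direction reached is at distance $\pi$ from the first, and it continues the geodesic. As $Y$ is complete, the extension continues indefinitely.

By hypothesis, $Y$ contains the $e$-kites of chambers $g'K$ and $g''K$ with $g'\in g\langle a\rangle\setminus\{g\}$ and $g''\in g\langle c\rangle\setminus\{g\}$. In the link of $gv_e$, their edges meet the edge of $g$. So $g'$ and $g''$ are unmarked, by (C1) and Lemma 4.1. Exactly one of $(g,a)$ and $(g,c)$ lies in $\Omega$, so
$$\chi(g')=\chi(g\langle a\rangle)\ne\chi(g\langle c\rangle)=\chi(g'').$$

Extend the diagonals from $gv_e$ to $g'o$ and to $g''o$ to rays in $Y$. Each ray starts in $N_\Omega$ and leaves it at once. Distance to $N_\Omega$ is a convex function along each ray, so it stays positive and tends to infinity. By Lemma 4.2, the rays lie on opposite sides. ∎

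## 5. Proof of Theorem B

Hyperbolicity was proved in Lemma 3.1. We prove virtual specialness by induction on the number of vertices plus the number of edges of $\Gamma$.

If $\Gamma$ is complete with at most two vertices, then $G$ is finite. If $\Gamma$ has non-adjacent vertices $s,t$, then
$$G=G_{S\setminus\{s\}}*_{G_{S\setminus\{s,t\}}}G_{S\setminus\{t\}} .$$
The three subgroups are quasiconvex by Lemma 3.1 and virtually special by induction, so (F4) applies to the Bass–Serre tree.

We may therefore assume the setting of Section 4. Each class $\Omega$ gives a wall, namely the partition of the vertices of $\Theta$ into its two sides. Each edge of $\Theta$ crosses at most one wall, so any two vertices are separated by finitely many walls. Lemma 4.3 with $Y=X$ shows that both sides of each wall contain points arbitrarily far from it. Thus the wall stabilisers are quasiconvex and, up to index 2, of codimension one.

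Let $C$ be the dual CAT(0) cube complex. By (F3), $G$ acts cocompactly on $C$. By (F4), the cell stabilisers are quasiconvex. By (F4) and (F5), it suffices to show that the stabiliser $H$ of a vertex $\omega$ of $C$ is virtually special. Being quasiconvex, $H$ is finitely presented.

**Step 1. An $H$-cocompact subcomplex $Y$ of $X$ cannot have points arbitrarily far from a carrier on both of its sides.**

The vertex $\omega$ is an $H$-invariant choice of one side of each wall. For all but finitely many walls, the chosen side contains $o$. Let $R$ bound the distances from $o$ to the carriers of the exceptions. By invariance, if $h\in H$ and $\operatorname{dist}(ho,N_\Omega)>R$, then $ho$ lies on the side of $\Omega$ chosen by $\omega$.

Now $Y$ lies within some distance $R'$ of $Ho$. A point of $Y$ farther than $R+R'$ from $N_\Omega$ is joined to such a point $ho$ by a segment missing $N_\Omega$. So it also lies on the chosen side.

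**Step 2. $H$ lifts to the universal cover of a cocompact subcomplex.**

For a connected $H$-invariant subcomplex $Z$ containing $o$, let $\widehat H(Z)$ be the group of all lifts of elements of $H$ to the universal cover of $Z$. Equivalently, its elements are pairs consisting of $h\in H$ and a homotopy class of paths in $Z$ from $o$ to $ho$. There is an exact sequence
$$1\to\pi_1Z\to\widehat H(Z)\to H\to1,$$
natural under inclusions of subcomplexes.

Let $Z_n$ be the union of the chambers $hgK$, where $h\in H$ and $g$ has word length at most $n$. These subcomplexes are $H$-cocompact and exhaust $X$. They are connected for large $n$, since $H$ is finitely generated. As $X$ is simply connected, $\varinjlim\widehat H(Z_n)=H$. As $H$ is finitely presented, its identity map factors through some $\widehat H(Z_n)$. So the sequence splits for $Z=Z_n$.

**Step 3. We may take $Z$ to contain no $e$-kite.**

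Suppose an edge of $Z$ lies in exactly one kite of $Z$. Remove the $H$-orbits of that open edge and that open kite. The four sides of a kite lie in different $G$-orbits, so this is a family of elementary collapses in distinct kites. It preserves the vertex set, the homotopy type and $\widehat H(Z)$, and it reduces the number of orbits of kites.

After finitely many such steps, every edge of $Z$ lies in no kite of $Z$ or in at least two. Let $Y$ be the union of the remaining kites. By Lemma 4.3 and Step 1, $Y$ contains no $e$-kite.

**Step 4. $H$ is virtually special.**

Let $X^\circ$ be $X$ with all open $e$-kites removed. Let $G^\circ$ be the group of all lifts of elements of $G$ to the universal cover of $X^\circ$. Since $Z\subseteq X^\circ$, the splitting gives a homomorphism $H\to G^\circ$ whose composite with $G^\circ\to G$ is the inclusion.

Let $\Gamma-e$ be $\Gamma$ with the edge $e$ deleted, and let $K'\subset K$ be its chamber. Then $X^\circ$ is obtained from $GK'$ by attaching the $e$-vertices and the translates of the edges $[v_a,v_e]$ and $[v_c,v_e]$.

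The kernel of $G_{\Gamma-e}\to G$ acts freely on $X_{\Gamma-e}$, because all local groups embed in $G$. The quotient is $GK'$. So the universal cover of $GK'$ is $X_{\Gamma-e}$, and the group of lifts of $G$ to it is $G_{\Gamma-e}$.

In the universal cover of $X^\circ$, collapse each copy of $X_{\Gamma-e}$ to a point. The result is a tree on which $G^\circ$ acts cocompactly. Its edge stabilisers are finite, and its vertex stabilisers are isomorphic to $G_{\Gamma-e}$ or $Q_e$. Hence $G^\circ$ is hyperbolic and these stabilisers are quasiconvex. By induction and (F4), $G^\circ$ is virtually special.

Finally, $H$ is undistorted in $G$, and $G^\circ\to G$ is Lipschitz for word metrics. So $H$ is undistorted, hence quasiconvex, in $G^\circ$. By (F5), $H$ is virtually special. ∎

## 6. Proof of Theorem A

Let $T\subseteq S$ and $g\in A_\Gamma\setminus A_T$. We find a finite quotient in which the image of $g$ lies outside the image of $A_T$. The case $T=\varnothing$ is residual finiteness.

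Use the standard angles. Let $X_\infty$ be the complex of Section 3 for $A_\Gamma$ itself, and let $\gamma$ be the geodesic from $o$ to $go$ in $X_\infty$. It is a concatenation of finitely many segments $\gamma_i$, each contained in a cell of a chamber $g_iK$.

Any system of $p$-fillings gives a homomorphism $\phi:A_\Gamma\to G$ and an equivariant map $X_\infty\to X$ that is isometric on cells. We choose the fillings so that the image of $\gamma$ is still a geodesic. Consider the junction $g_ix$ of $\gamma_i$ and $\gamma_{i+1}$, where $x\in K$.

* If $x$ lies in no mirror, the link at the junction maps isomorphically.
* Suppose $x$ lies in the $s$-mirror and in no other. Then $g_{i+1}=g_is^k$ for some $k$, and we require $p>|k|$. The link is a complete bipartite graph, or a union of arcs of length $\pi$ between two poles. The two chambers stay distinct if they were distinct, so the distance between the two directions of $\gamma$ is unchanged.
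* Suppose $x=v_f$. Translate the link by $g_i^{-1}$. We require $Q_f$ to preserve all distances between endpoints of the edges $1$ and $g_i^{-1}g_{i+1}$ of the coset graph. Distances between points of these edges are then also preserved.

These are finitely many requirements. By Proposition 2.1, for one sufficiently large even $p$ they can all be met by finite $p$-fillings, with cut systems whenever $m_f\ge4$. The image $\bar\gamma$ of $\gamma$ is then a local geodesic in the CAT(0) space $X$. So it is the geodesic from $o$ to $\phi(g)o$.

The component of $A_\Gamma K_T$ containing $o$ is $A_TK_T$, because the stabiliser of each point of $K_T$ lies in $A_T$. Since $g\notin A_T$, the path $\gamma$ leaves $A_\Gamma K_T$. The map $X_\infty\to X$ commutes with the projections to $K$, so $\bar\gamma$ leaves $GK_T$. But $G_TK_T$ is convex by Lemma 3.1. Hence $\phi(g)\notin G_T=\phi(A_T)$.

By Theorem B, $G$ is hyperbolic and virtually special. By Lemma 3.1 and (F5), $G_T$ is separable in $G$. So some finite quotient of $G$ separates $\phi(g)$ from $G_T$, as required. ∎
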